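\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
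\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\sw}{\mathbf{s}}
\newcommand{\rhobar}{\bar{\rho}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}

\title[Effective Breuil--M\'ezard cycles when $l\neq p$]{Effective Breuil--M\'ezard cycles for reductive groups when $l\neq p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tame Breuil--M\'ezard conjecture, with effective cycles, for every unramified reductive group $G$ over a $p$-adic field and every prime $l\neq p$, including $l=2$ and the bad primes. When $G$ has connected centre the cycles come from an exact functor, constructed locally, from representations of the finite reductive group to coherent sheaves on the space of tame $L$-parameters.
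\end{abstract}

\maketitle

\section{Introduction}

Let $p$ and $l$ be distinct primes, and let $F/\QQ_p$ be a finite extension with residue field $k$ of order $q$. Let $G$ be a connected reductive group over $\Oc_F$, with dual group $H$, and put $\Gamma=G(k)$. Our coefficient field is a large finite extension $E/\QQ_l$, with integers $\Oc$, uniformiser $\varpi$ and residue field $\FF$. A tamely ramified $L$-parameter
\[\rhobar:G_F\to{}^LG(\FF)\]
has a universal lifting ring $R^\square(\rhobar)$. We show that the degeneration modulo $l$ of the components of $\Spec R^\square(\rhobar)$ is governed by the decomposition matrix of $\Gamma$. For $G=GL_2$ and $l$ odd, this is the tame case of the main theorem of Shotton's paper \cite{Sh16}. Here there is no condition on $G$, $l$ or $p$.

Our inertial types are pairs $\tau=(w,t)$, with $w$ in the Weyl group and $t$ an element of a maximal torus of $H$ on which Frobenius acts as $w$. Such a pair determines a Deligne--Lusztig virtual representation $\sigma(\tau)$ of $\Gamma$. It also determines a cycle $\Cc(\rhobar,\tau)$ on $\Spec R^\square(\rhobar)\otimes\FF$ (definition \ref{def:cycle}). If $t$ is in general position then $\sigma(\tau)$ is irreducible, and $\Cc(\rhobar,\tau)$ is the special fibre of the locus of lifts of inertial type $t$. In general each component of the generic fibre is counted with an explicit multiplicity, which is a trace on the cohomology of a Springer fibre. Write $m(\theta,\overline{\sigma(\tau)})$ for the coefficient of an irreducible $\FF$-representation $\theta$ in the reduction of $\sigma(\tau)$. Our main result (theorem \ref{thm:BM}) is as follows.

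\begin{theorem*}
For every $G$, every $l\neq p$ and every tame $\rhobar$, there are effective cycles $\Cc(\rhobar,\theta)$ on $\Spec R^\square(\rhobar)\otimes\FF$, indexed by the irreducible $\FF$-representations $\theta$ of $\Gamma$, such that
\[\Cc(\rhobar,\tau)=\sum_\theta m(\theta,\overline{\sigma(\tau)})\,\Cc(\rhobar,\theta)\]
for all $\tau$.
\end{theorem*}

More is true. The assignment $\sigma(\tau)\mapsto\Cc(\rhobar,\tau)$ extends to all representations of $\Gamma$, in a way that respects both effectivity and reduction modulo $l$. When $G$ has connected centre, this extension comes from an exact functor taking $\Gamma$-stable lattices to maximal Cohen--Macaulay modules (theorem \ref{thm:functor}). Such a functor is a local substitute for the patching functors of the Taylor--Wiles--Kisin method.

The original conjecture \cite{BM02}, in the geometric form of \cite{EG14}, concerns $l=p$. After the case of $GL_2$, Shotton proved the $l\neq p$ version for $GL_n$ and odd $l$ by global methods \cite{Sh18}, and gave a local proof for $GL_n$ in the tame case \cite{Sh22}. Dotto treated division algebras \cite{Do}. The local proof uses that, on each component, inertia is generically regular in a Levi subgroup. As is explained in \cite{Sh23}, this fails for general groups. On the other hand, a functor like ours is predicted by the categorical local Langlands conjecture \cite{Zhu20,EGH}. Zhu \cite{Zhu25} has proved the tame part of that conjecture with $\overline{\QQ}_l$-coefficients, and has results modulo $l$ when $l$ is large; see also \cite[\S3.2]{SY}. We do not use these results. They are not available at small primes, and we need a functor over $\Oc$ in order to compare the two fibres.

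The proof has three parts. By work of Eteve \cite{Et1,Et2}, the projective $\Oc\Gamma$-modules form the trace of Frobenius on a category of Soergel bimodules. Next, these bimodules act on a category of tilting vector bundles on the Grothendieck--Springer space of $H$, and the trace of Frobenius on this category is a sheaf on the space of parameters with an action of $\Gamma$. The use of traces follows \cite{BCHN,Zhu25}. The bundles are modelled on those of Bezrukavnikov and Mirkovi\'c \cite{Bez,BMi} and on the exotic sheaves of \cite{MR}. As we need them for the group and for every $l$, we construct them from scratch, ordering weights by their distance from a moving centre, an idea taken from \cite{SVdB,HLS}. The last and main part shows that the resulting sheaf is flat over $\Oc\Gamma$. We filter it by Weyl group orbits of weights and use Demazure operators to show that each graded piece is projective. This is what gives effectivity.

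We point out two things that we do not prove. First, for general $G$ we say nothing about wildly ramified $\rhobar$. Secondly, the $\sigma(\tau)$ do not in general span the Grothendieck group of $\Gamma$. Outside their span, our cycles are defined by means of our functor. We expect them to be the ones predicted by the local Langlands correspondence, but we have not made the comparison. The theorem above does not depend on it.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:types} defines the types and their cycles, and describes the projective representations of $\Gamma$. In section \ref{sec:BM} we state the main theorems and prove them, assuming the results of the last two sections. Section \ref{sec:calc} constructs the tilting bundles, section \ref{sec:exact} constructs the functor and proves that it is exact, and section \ref{sec:cycles} computes its cycles.

\section{Preliminaries}\label{sec:prelim}

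\subsection{Groups}
We regard $H$ as a pinned group over $\Oc$, of relative dimension $d$, with maximal torus $T$, weight lattice $\XX$ and Weyl group $W$. Let $B\supset T$ be the Borel subgroup with the negative roots, so that the line bundle $\Oc(\mu)$ on $\Bc=H/B$ is ample for regular dominant $\mu$. For a set $I$ of simple roots, $B_I\supset B$ is the corresponding parabolic subgroup. Let $\delta$ be the inverse of the pinned automorphism by which arithmetic Frobenius acts on $H$, and put
\[f(h)=\delta(h)^q.\]
We fix a Euclidean norm on $\XX\otimes\mathbb{R}$ that is invariant under $W$ and $\delta$. We allow ourselves to enlarge $E$ finitely many times, and we fix an embedding $E\subset\CC$.

A complex is \emph{connective} if it has no cohomology in positive degrees. An $H$-module $V$ is \emph{good} if it is finite free over $\Oc$ and has a good filtration, and \emph{tilting} if $V$ and $V^\vee$ are good. The regular representation $\Oc(H)$ is an increasing union of good modules, and every good module is a quotient of a tilting module by a good submodule \cite[II.4, II.B, II.E]{Jan}.

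\subsection{Parameters and cycles}
Let
\[X=\{(h,g)\in H\times H: ghg^{-1}=f(h)\}.\]
This is the space of tame parameters: a generator of tame inertia is sent to $h$, and a Frobenius element is sent to $\delta^{-1}(g)\rtimes\mathrm{Fr}$. It is a flat local complete intersection of relative dimension $d$ over $\Oc$, with reduced generic fibre \cite{DHKM}. For tame $\rhobar$, the ring $R^\square(\rhobar)$ is the completed local ring of $X$ at $\rhobar$.

Fix the conjugacy class of $h$ and, up to conjugation, the connected component of the variety of possible $g$. This divides $X_\CC$ into finitely many irreducible \emph{strata} of dimension $d$, whose closures are the irreducible components \cite[\S2]{Sh23}. We take $E$ so large that these are defined over $E$.

Let $\Zc(X_E)$ and $\Zc(X_\FF)$ be the groups of $d$-dimensional cycles, and write $[\Fc]$ for the cycle of a coherent sheaf $\Fc$. Taking the special fibre of the closure gives a map $\red:\Zc(X_E)\to\Zc(X_\FF)$. It commutes with flat pullback, and
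\begin{equation}\label{eq:red}
\red[\Fc_E]=[\Fc/\varpi]\quad\text{if $\Fc$ is flat over $\Oc$};
\end{equation}
see \cite[\S2.3]{Sh18}. We write $R_E(\Gamma)$ and $R_\FF(\Gamma)$ for the Grothendieck groups of representations. The reduction map between them is surjective, and is also denoted $\red$.

\subsection{Soergel bimodules}\label{sec:soergel}
Suppose that $G$ has connected centre, so that the derived group of $H$ is simply connected. Let $\Omega\subset T(\FF)$ be the finite set of $t$ with $f(t)\in Wt$. Its elements have order prime to $p$. Let $R$ be the completion of $\Oc(T)$ along $\Omega$. This is a semilocal regular ring, on which $W$ and $f$ act by automorphisms. Write $R^I$ for the invariants of the parabolic subgroup $W_I$.

By \cite{St} and \cite[\S1]{KL}, $R$ is free over $R^I$ and $R^I$ is free over $R^W$. Moreover the Demazure operator $\partial_I:R\to R^I$ is $R^I$-linear, $\partial_I(1)=1$, and the pairing $(a,b)\mapsto\partial_I(ab)$ is perfect.

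For a simple reflection $s$ put $A_s=R\otimes_{R^s}R$. For a word $\sw=(s_1,\dots,s_n)$ put $A_\sw=A_{s_1}\otimes_R\dots\otimes_RA_{s_n}$, and define integers $n_w(\sw)$ by
\[(1+s_1)\cdots(1+s_n)=\sum_w n_w(\sw)\,w.\]
Let $\Sc$ be the monoidal category of summands of finite sums of the bimodules $A_\sw$. We often omit the symbol $\otimes_R$. Since $A_s$ is self-dual, every object of $\Sc$ has a dual. Pullback by $f$ on both sides is a monoidal autoequivalence $f^*$ of $\Sc$.

We have $R\otimes_{R^I}R\in\Sc$. Indeed, if $\sw$ is a reduced word for the longest element of $W_I$, then the natural map $R\otimes_{R^I}R\to A_\sw$ is split by
\[a_0\otimes\dots\otimes a_n\mapsto a_0\partial_{s_1}a_1\cdots\partial_{s_n}a_n\in\End_{R^I}(R)\cong R\otimes_{R^I}R.\]

\begin{definition}
The \emph{trace category} $\Pc$ has the same objects as $\Sc$, and its morphisms are the coends
\[\Hom_\Pc(A,A')=\int^{C\in\Sc}\Hom_\Sc(C\otimes A,\ A'\otimes f^*C).\]
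The composite of $(C,u)$ and $(C',u')$ is $(C'\otimes C,(u'\otimes1)\circ(1\otimes u))$. A \emph{$\Pc$-module} is a covariant $\Oc$-linear functor from $\Pc$ to $\Oc$-modules. It is \emph{projective} if it is a summand of a sum of representable functors.
\end{definition}

Taking $C=R$ gives a functor $\Sc\to\Pc$. In particular, right multiplication gives an action of $R$ on each object of $\Pc$.

\section{Types}\label{sec:types}

\subsection{Inertial types}
An \emph{inertial type} is a pair $\tau=(w,t)\in W\times T(E)$ with $f(t)=wt$.

Let $x=(h,g)\in X(\CC)$. Let $\Bc_h$ be the variety of $yB\in\Bc$ with $y^{-1}hy\in B$, and let $\Bc_{h,t}$ be the open and closed subset on which $y^{-1}hy$ has image $t$ in $T$. The Springer action of $w$ maps $H^*(\Bc_{h,t})$ to $H^*(\Bc_{h,wt})$. We normalise it to be the permutation action when $h$ is regular semisimple. The map $\phi(yB)=g^{-1}\delta(y)B$ takes $\Bc_{h,t}$ to $\Bc_{h,f(t)}$. Put
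\[m(\tau,x)=\sum_i(-1)^i\tr\bigl(\phi^*\circ w\mid H^i(\Bc_{h,t})\bigr).\]
This integer is constant on each stratum. We denote its value on the stratum dense in a component $\cf$ by $m(\tau,\cf)$.

\begin{definition}\label{def:cycle}
Put $\Cc(\tau)=\sum_\cf m(\tau,\cf)[\cf]\in\Zc(X_E)$. Let $\Cc(\rhobar,\tau)$ be the pullback of $\red\Cc(\tau)$ to $\Spec R^\square(\rhobar)\otimes\FF$.
\end{definition}

\subsection{$K$-types}
Let $T_w$ be the maximal torus of $G_k$ dual to $T$ with Frobenius $w^{-1}f$. Then $t$ is a character of $T_w(k)$, and we put
\[\sigma(\tau)=(-1)^{\ell(w)}R_{T_w}^G(t)\in R_E(\Gamma),\]
where $R_{T_w}^G$ is Deligne--Lusztig induction \cite{DL}. Characters of $T_w(k)$ are identified with points of $T$ by means of the chosen generator of tame inertia. The other possible normalisation would replace each $\sigma(\tau)$ by its dual, which does not affect the theorem in the introduction.

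\begin{remark}
If $t$ has trivial stabiliser in $W$, then $\Cc(\tau)$ is the component on which $h$ is conjugate to $t$. For $G=GL_2$ and $t=1$, let $\cf_0$ and $\cf_1$ be the components on which $h$ is generically trivial and regular unipotent. The two types $(w,1)$ give the sum and the difference of the Steinberg and trivial representations, and their cycles are $2[\cf_0]+[\cf_1]$ and $[\cf_1]$. So the trivial representation corresponds to $[\cf_0]$ and the Steinberg representation to $[\cf_0]+[\cf_1]$, as in \cite{Sh16}.
\end{remark}

\subsection{Projective representations}
Suppose that $G$ has connected centre. If $D$ is a torus quotient of $G_k$ by a connected subgroup, then its dual $\hat D$ is a central torus in $H$. A point $\chi\in\hat D(\Oc)$ fixed by $f$ is a character of $D(k)$, and hence of $\Gamma$. We call such a $\chi$ a \emph{twisting character}. It acts by translation on $R$, hence on $\Sc$ and $\Pc$, and it acts on $X$ by $(h,g)\mapsto(\chi h,g)$.

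\begin{proposition}\label{prop:trace}
There is a fully faithful functor $\Pi$ from $\Pc$ to finitely generated projective $\Oc\Gamma$-modules with the following properties.
\begin{enumerate}
\item Every indecomposable projective module is a summand of some $\Pi(A)$.
\item The generalised $t$-eigenspace of $R$ on $\Pi(A_\sw)\otimes E$ has class $\sum_wn_w(\sw)\,\sigma(w,t)$, where the sum is over those $w$ with $f(t)=wt$.
\item For a twisting character $\chi$, we have $\Pi(\chi_*A)\cong\chi\otimes\Pi(A)$ naturally in $A\in\Pc$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\HH$ be the free monodromic Hecke category of $G_{\bar k}$, with monodromy in $\Omega$. The other summands of the Hecke category do not contribute to the trace of Frobenius. We use the following standard facts, which involve no condition on $l$ (see \cite{BY,Gou,Et1}, and the review in \cite[\S3]{Et3}).

The monoidal category $\HH$ has left and right monodromy actions of $R$. It contains invertible objects $\Delta_w$ and $\nabla_w=\Delta_{w^{-1}}^{-1}$, where $\Delta_w$ is the product of the $\Delta_s$ along a reduced word, and $\RHom(\Delta_w,\nabla_{w'})$ is $R$ if $w=w'$ and zero otherwise. Its tilting objects are those with both a standard and a costandard filtration. They are generated under products, sums and summands by objects $\mathsf T_s$, which fit into triangles
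\[\Delta_s\to\mathsf T_s\to\Delta_1,\qquad\Delta_1\to\mathsf T_s\to\nabla_s.\]
The composite $\Delta_1\to\mathsf T_s\to\Delta_1$ is a unit times $1-e^\alpha$, where $\alpha$ is the root of $H$ attached to $s$. Finally, $\HH$ is the ind-completion of the bounded homotopy category of tilting objects.

We also use two theorems of Eteve, valid for all $l\neq p$.
\begin{itemize}
\item The categorical trace of Frobenius on $\HH$ is the derived category of representations of $\Gamma$. The trace of $\Delta_w$ is the compactly supported cohomology of the corresponding Deligne--Lusztig variety, shifted by $\ell(w)$, with monodromy acting through the finite torus \cite[Theorem 1.3.1]{Et1}, \cite[\S\S1.2, 2.2]{Et2}.
\item The traces of the tilting objects are projective modules in degree $0$, and they generate \cite[\S\S1.2, 2.3]{Et2}.
\end{itemize}
The second theorem was found independently by Zhu \cite{Zhu25}.

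We now identify the tilting objects with $\Sc$. This is the Soergel theory of \cite{BR,Gou,Et3}. Since \cite{Et3} imposes a condition on $l$, we give the argument. The category $\HH$ acts on the category of free monodromic Whittaker sheaves on the basic affine space, and restriction to the open cell identifies the latter with the derived category of $R$. This gives a monoidal functor $\VV$ from $\HH$ to complexes of $R$-bimodules. It is equivariant for Frobenius, because the Whittaker datum can be chosen over $k$. The tensor product of an Artin--Schreier sheaf with a tame rank one local system on $\mathbb G_m$ has cohomology of rank one, in degree one. Hence $\VV(\Delta_s)$ is the bimodule $R_s$, where $R_w$ denotes the structure sheaf of $\{(wt,t)\}$. So $\VV(\Delta_w)\cong R_w\cong\VV(\nabla_w)$.

The two triangles show that $\VV(\mathsf T_s)$ is a sub-bimodule of $R\oplus R_s$ which surjects onto each factor and meets $R$ in $(1-e^\alpha)R$. It is therefore isomorphic to $\{(a,b):a\equiv b\bmod 1-e^\alpha\}$. This is $A_s$, because $\pair{\XX}{\alpha}=\ZZ$.

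A tilting object $\mathsf T$ has the subobject $\Hom(\Delta_1,\mathsf T)\otimes\nabla_1$, and the quotient is filtered by summands of the $\nabla_w$ with $w\neq1$. There are no non-zero bimodule maps $R\to R_w$ for $w\ne1$, so $\Hom(\Delta_1,\mathsf T)=\Hom(R,\VV\mathsf T)$. Tilting objects have tilting duals, so $\VV$ is fully faithful on them. Thus they form a monoidal category equivalent to $\Sc$, with Frobenius acting as $f^*$ or its inverse. Exchanging the two sides of the bimodules if necessary, we may assume that the trace relation is the one used to define $\Pc$.

In the trace of a rigid monoidal category, the complex of morphisms between the traces of two objects is the derived version of the coend defining $\Pc$ (see for instance \cite{GHW}). There are no non-zero $\mathrm{Ext}^i$ with $i\neq0$ between tilting objects, so its $H^0$ is $\Hom_\Pc$. This gives $\Pi$ and (1). Part (2) follows from the standard filtration of $\mathsf T_{s_1}\cdots\mathsf T_{s_n}$. For (3), tensor with the rank one local system on $G_{\bar k}$ attached to $\chi$. It is multiplicative, Frobenius-invariant and trivial on unipotent subgroups. So tensoring with it is a monoidal autoequivalence of $\HH$ which induces translation by $\chi$ on $\Sc$ and $\chi\otimes-$ on the trace.

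The references use $\overline{\ZZ}_l$-coefficients. As $\Sc$ has finitely many indecomposable objects and the morphism spaces in $\Pc$ are finite, everything descends to $\Oc$ after enlarging $E$.
\end{proof}

\section{The Breuil--M\'ezard conjecture}\label{sec:BM}

\begin{theorem}\label{thm:functor}
Suppose that $G$ has connected centre. There is an exact $\Oc$-linear functor $M$ from finitely generated $\Oc\Gamma$-modules to coherent sheaves on $X$ such that:
\begin{enumerate}
\item if $L$ is free over $\Oc$, then $M(L)$ is maximal Cohen--Macaulay;
\item the homomorphism $R_E(\Gamma)\to\Zc(X_E)$ given by $L\otimes E\mapsto[M(L)_E]$ takes $\sigma(\tau)$ to $\Cc(\tau)$ for every $\tau$;
\item $M(\chi\otimes L)\cong\chi_*M(L)$ for every twisting character $\chi$.
\end{enumerate}
\end{theorem}

\begin{proof}
In section \ref{sec:exact} we construct a functor $\Mc$ from $\Pc$ to finite $\Oc(X)$-modules. By proposition \ref{prop:trace} there is an $(\Oc(X),\Oc\Gamma)$-bimodule $\mathbf M$, finite over $\Oc(X)$, with $\Mc(A)=\mathbf M\otimes_{\Oc\Gamma}\Pi(A)$. Put $M(L)=\mathbf M\otimes_{\Oc\Gamma}L$. By proposition \ref{prop:flat}, $\Mc$ is a filtered colimit of projective $\Pc$-modules and commutes with twisting. So $\mathbf M$ is flat over $\Oc\Gamma$, the functor $M$ is exact, and (3) holds.

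Proposition \ref{prop:MCM} gives (1) for projective $L$. A general lattice $L$ has an infinite right resolution by finitely generated projective modules, so (1) follows from the depth lemma.

Write $\cyc$ for the homomorphism in (2). Propositions \ref{prop:trace}(2) and \ref{prop:lefschetz} give
\[\sum_wn_w(\sw)\cyc\sigma(w,t)=\sum_wn_w(\sw)\,\Cc(w,t)\]
for all $\sw$ and $t$. If $\sw$ is a reduced word for $w$ then $n_w(\sw)=1$, and all other terms have smaller length. So (2) follows by induction on $\ell(w)$.
\end{proof}

\begin{theorem}\label{thm:BM}
Let $G$ be arbitrary. There are homomorphisms
\[\cyc:R_E(\Gamma)\to\Zc(X_E)\quad\text{and}\quad\overline{\cyc}:R_\FF(\Gamma)\to\Zc(X_\FF),\]
both taking genuine representations to effective cycles, such that
\[\cyc\sigma(\tau)=\Cc(\tau)\quad\text{and}\quad\red\circ\cyc=\overline{\cyc}\circ\red.\]
In particular, let $\Cc(\rhobar,\theta)$ be the pullback of $\overline{\cyc}(\theta)$ to $\Spec R^\square(\rhobar)\otimes\FF$. Then $\Cc(\rhobar,\theta)$ is effective, and for every $\tau$ we have
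\[\Cc(\rhobar,\tau)=\sum_\theta m(\theta,\overline{\sigma(\tau)})\,\Cc(\rhobar,\theta).\]
\end{theorem}

\begin{proof}
If $G$ has connected centre, define $\cyc$ as above and put $\overline{\cyc}(\theta)=[M(\theta)]$. For a lattice $L$, exactness shows that $M(L)$ is $\Oc$-flat and that $M(L)/\varpi=M(L/\varpi)$. Now apply \eqref{eq:red}.

In general, choose a regular embedding $G_k\subset\tilde G$, so that $\tilde G$ has connected centre and $D=\tilde G/G_k$ is a torus. We put a tilde on objects attached to $\tilde G$. Then $\tilde\Gamma/\Gamma=D(k)$, and $\tilde H\to H$ is surjective with kernel $\hat D$. Since $z\mapsto zf(z)^{-1}$ is an isogeny of $\hat D$, the map $\pi:\tilde X\to X$ is an fppf torsor under $\hat D^f\times\hat D$. Hence $\pi^*$ is injective on the cycles of each fibre and commutes with $\red$, and a cycle is effective if and only if its pullback is. The image of $\Zc(X_E)$ consists of the cycles invariant under $\hat D^f(E)$.

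If $L$ is a representation of $\Gamma$, then $\Ind_\Gamma^{\tilde\Gamma}L$ is isomorphic to each of its twists by characters of $D(k)$. By theorem \ref{thm:functor}(3), we may therefore define $\cyc$ by
\[\pi^*\cyc(L)=\cyc(\Ind L).\]
Induction commutes with reduction, so $\red\circ\cyc$ vanishes on the kernel of $\red$. It thus factors through a map $\overline{\cyc}$ on $R_\FF(\Gamma)$, and $\pi^*\overline{\cyc}(\theta)=\overline{\cyc}(\Ind\theta)$. Both maps therefore preserve effectivity.

Finally, $\Ind\sigma(w,t)=\sum\sigma(w,\tilde t)$, the sum being over the lifts $\tilde t$ of $t$ with $f(\tilde t)=w\tilde t$. If $\tilde h$ lifts $h$, then $\Bc_{h,t}$ is the disjoint union of the $\Bc_{\tilde h,\tilde t}$ over all lifts $\tilde t$. Only the lifts with $f(\tilde t)=w\tilde t$ contribute to the trace of $\phi^*\circ w$. So $\pi^*\Cc(w,t)=\sum\Cc(w,\tilde t)$, and $\cyc\sigma(w,t)=\Cc(w,t)$.
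\end{proof}

\begin{remark}
For general linear and unitary groups the $\sigma(\tau)$ span $R_E(\Gamma)\otimes\QQ$, and so the identities in the theorem determine the $\Cc(\rhobar,\theta)$.
\end{remark}

\section{Calculations}\label{sec:calc}

From now on $G$ has connected centre.

\subsection{The Grothendieck--Springer space}
Put $Y_I^\circ=H\times^{B_I}B_I$ and $Y^\circ=Y^\circ_\emptyset$. These schemes are smooth over $\Oc$ of relative dimension $d$, with trivial canonical bundles. Let $Z$, $Y_I$ and $Y$ be the base changes of $H$, $Y_I^\circ$ and $Y^\circ$ along $\Spec R^W\to T/W$. They are regular, and $\pi^!=\pi^*$ for each of the natural maps $\pi$ between them.

Let $U\subset Z$ be the union of the regular semisimple locus and the regular locus of the generic fibre. The complement of $U$ has codimension at least two in $Z$, and the same holds for the complement of its preimage $Y_U$ in $Y$. Over $U$ we have
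\[Y_{I,U}=U\times_{\Spec R^W}\Spec R^I.\]
Hence $\Sc$ acts on equivariant vector bundles on $Y_U$, by $A\otimes_R-$.

The map $f(h,yB)=(f(h),\delta(y)B)$ is an automorphism of $Y$. Indeed, $f$ is an automorphism of $R$, and on the graded pieces of the unipotent radical of $B$ the $q$th power map is multiplication by elements $1+e^\beta+\dots+e^{(q-1)\beta}$, which are units of $R$. It follows that $f$ is also an automorphism of $Z=\Spec\Oc(Y)^W$, and it preserves $U$.

Let $\Dc$ be the thick subcategory of the $H$-equivariant derived category of $Y$ generated by the line bundles $\Oc(\mu)$. We write $\Hom$ for equivariant morphisms and $\Hom_Y$ for all morphisms, so that $\RHom_Y(N,N')=\RHom(N,\Oc(H)\otimes N')$.

\begin{lemma}\label{lem:linebundles}
\begin{enumerate}
\item The complex $\RHom(\Oc(\nu),\Oc(\mu))$ is perfect over $R$. It vanishes unless $\nu\geq\mu$, and it equals $R$ if $\nu=\mu$.
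\item If $V$ is good and $\eta$ is dominant, then $\RHom(\Oc,V\otimes\Oc(\eta))$ is connective.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\RHom(\Oc,V\otimes\Oc(\mu))=\RG(B,\Oc(B)\otimes V\otimes\mu)\otimes_{\Oc(T)}R$, where $B$ acts on $\Oc(B)$ by conjugation. This is the weight zero part of the normalised Hochschild complex of the unipotent radical. The functions on the unipotent radical that vanish at $1$ have strictly positive weights, and (1) follows.

By Nakayama's lemma, it is enough to prove (2) over $\overline{\FF}$. We use the following results of van der Kallen and Mathieu \cite{vdK89,vdK93}, valid in every characteristic. The $B\times B$-module $\Oc(B)$ is filtered by modules $\mathsf P\boxtimes\mathsf Q$, with $\mathsf P$ a dual Joseph module and $\mathsf Q$ a minimal relative Schubert module. For any two such modules, $H^{i}(B,\mathsf P\otimes\mathsf Q)=0$ for $i>0$. Lastly, $\mathsf P\otimes V\otimes\eta$ is filtered by dual Joseph modules. Together these give the vanishing.
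\end{proof}

\subsection{Reflection functors}
Let $\alpha$ be a simple root, with reflection $s$, and let $\pi_s:Y\to Y_s=Y_{\{\alpha\}}$ be the projection. The derived functor $\Xi_s=\pi_s^*\pi_{s*}$ is self-adjoint, and over $U$ it is $A_s\otimes_R-$. Let $J_s$ be the fibre of the counit $\Xi_s\to1$. For a word $\sw$ we write $\Xi_\sw$ and $J_\sw$ for the corresponding composites. All these functors commute with tensoring by $H$-modules.

\begin{lemma}\label{lem:rankone}
\begin{enumerate}
\item $J_s\Oc(\mu)$ is an iterated extension of one copy of $\Oc(s\mu)$ and of shifts of bundles $\Oc(\nu)$. Each such $\nu$ lies in $\mu+\ZZ\alpha$ strictly between $\mu$ and $s\mu$, except that $\nu=\mu$ may also occur if $\pair\mu\alpha<0$.
\item $J_s$ is an autoequivalence of $\Dc$, with inverse the cone of the unit $1\to\Xi_s$. It is semilinear for the action of $s$ on $R$.
\end{enumerate}
\end{lemma}

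\begin{proof}
The scheme $Y$ is a divisor in the $\mathbb P^1$-bundle $Y_s\times_{H/B_{\{\alpha\}}}\Bc$ over $Y_s$, with ideal sheaf $\Oc(-\alpha)$. Let $\mathsf I(\nu)$ be the complex on $Y$ attached to the derived induction of $\nu$ from $B$ to $B_{\{\alpha\}}$. We get a triangle
\[\mathsf I(\mu)\to\Xi_s\Oc(\mu)\to\mathsf I(\mu-\alpha)[1],\]
and the counit restricts to the evaluation map $\mathsf I(\mu)\to\Oc(\mu)$. Listing the weights gives (1).

Let $J'_s$ be the cone of the unit. It is right adjoint to $J_s$, and $J'_sN=(J_sN^\vee)^\vee$ by Grothendieck duality. Choose $\omega\in\XX$ with $\pair\omega\alpha=1$. By (1) and duality, $J_s$ takes $\Oc$ to $\Oc$ and $\Oc(\omega)$ to $\Oc(s\omega)$, and $J'_s$ takes them back. So the unit and counit of the adjunction, evaluated on these objects, are maps of line bundles. They are isomorphisms over $U$, where $J_s=R_s\otimes_R-$, and hence everywhere. Locally on $Y_s$, each of the pairs $\Oc,\Oc(\omega)$ and $\Oc,\Oc(s\omega)$ generates. So $J_s$ is an equivalence.

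The kernel of $J_s$ is the ideal of the diagonal in $Y\times_{Y_s}Y$. It is torsion-free over $R$, so semilinearity can be checked over $U$.
\end{proof}

\subsection{Alcoves}
An \emph{alcove} is a component of the complement in $\XX\otimes\mathbb R$ of the hyperplanes $\pair x\beta=n$, for roots $\beta$ and $n\in\ZZ$. Let $\ab_+$ be the alcove on which $0<\pair x\beta<1$ for all $\beta>0$, and put $\ab_-=-\ab_+$.

Let $c$ be a point of an alcove. We say that $N\in\Dc$ is \emph{$c$-costandard for $\mu$} if
\begin{itemize}
\item $N\cong\Oc(\mu)$ in the quotient of $\Dc$ by the $\Oc(\nu)$ with $|\nu-c|<|\mu-c|$; and
\item $\RHom(\Oc(\nu),N)=0$ for all $\nu\neq\mu$ with $|\nu-c|\leq|\mu-c|$.
\end{itemize}
Such an object is unique up to isomorphism. We define \emph{$c$-standard} objects in the same way, using $\RHom(N,\Oc(\nu))$.

There are two kinds of \emph{move}, each of which takes (co)standard objects for $(c,\mu)$ to (co)standard objects for the transformed pair. The first is translation by $\omega\in\XX$, with the functor $\Oc(\omega)\otimes-$. The second is a simple reflection $s$, with the functor $J_s$, and is allowed when $0<\pair c\alpha<1$. To check the second, note that under this inequality each $\nu$ in lemma \ref{lem:rankone}(1) satisfies $|\nu-sc|<|\mu-c|$. Let $S$ be a set of weights lying between an open ball about $c$ and its closure. By induction on the distance, $J_s$ takes the subcategory generated by the $\Oc(\nu)$, $\nu\in S$, onto that generated by the $\Oc(s\nu)$. The claim follows.

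By translating first, we get for each alcove and each simple reflection $s$ a composite of moves with linear part $s$. It depends only on the integer part of $\pair c\alpha$, and it replaces $\mu-c$ by $s(\mu-c)$.

\begin{lemma}\label{lem:standard}
For each alcove $\ab$ and weight $\mu$, there are objects $\Delta^\ab_\mu$ and $\nabla^\ab_\mu$ that are respectively $c$-standard and $c$-costandard for $\mu$, for all $c\in\ab$. Moreover:
\begin{enumerate}
\item If $\mu-c_0$ is dominant for some $c_0$ in the closure of $\ab$, then $\nabla_\mu^\ab=\Oc(\mu)$. If it is antidominant, then $\Delta_\mu^\ab=\Oc(\mu)$.
\item $\RHom(\Delta_\mu^\ab,\nabla_\nu^\ab)$ is free of rank one over $R$ if $\mu=\nu$, and is zero otherwise.
\item Suppose that $\ab$ and $\ab'$ are separated only by the hyperplane $\pair x\beta=n$, with $\beta>0$. Then $\nabla_\mu^\ab=\nabla_\mu^{\ab'}$ if $\pair\mu\beta\geq n$, and $\Delta_\mu^\ab=\Delta_\mu^{\ab'}$ if $\pair\mu\beta\leq n$.
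\end{enumerate}
\end{lemma}

\begin{proof}
We treat the costandard objects; the other case is symmetric. If $\nu>\mu$ and $\mu-c_0$ is dominant, then
\[|\nu-c|^2-|\mu-c|^2=2(\nu-\mu,\mu-c_0)+2(\nu-\mu,c_0-c)+|\nu-\mu|^2\]
is positive for all $c$ close to $c_0$. By lemma \ref{lem:linebundles}, $\Oc(\mu)$ is $c$-costandard for such $c$. A sequence of moves depending only on $\ab$ and $\mu$ makes $\mu-c$ dominant. This proves existence, and (1) follows by uniqueness.

The vanishing in (2) is immediate from the definitions. If $\mu=\nu$, we apply moves until $\nabla_\mu=\Oc(\mu)$. Then $\RHom(\Delta_\mu,\Oc(\mu))=\RHom(\Oc(\mu),\Oc(\mu))=R$.

For (3), let $c_0$ be a general point of the common wall, so that $\pair{\mu-c_0}\beta\geq0$. If $\pair{\mu-c_0}\alpha<0$ for a simple root $\alpha$, then $\alpha\neq\beta$. So the same composite of moves with linear part $s_\alpha$ applies to both $\ab$ and $\ab'$, and it keeps $\beta$ positive. After finitely many such steps $\mu-c_0$ is dominant, and (1) applies to both alcoves.
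\end{proof}

Fix $\ab$ and a general $c\in\ab$. By (2), every $N\in\Dc$ has a finite functorial filtration with graded pieces $\RHom(\Delta^\ab_\mu,N)\otimes_R\nabla^\ab_\mu$, in which the weights closest to $c$ come first. We call $N$ \emph{positive} for $\ab$ if all the $\RHom(\Delta^\ab_\mu,N)$ are connective, and \emph{$\nabla$-filtered} if they are projective $R$-modules in degree $0$. We define \emph{$\Delta$-filtered} objects dually.

\begin{lemma}\label{lem:wall}
In the situation of lemma \ref{lem:standard}(3), suppose that $\pair x\beta<n$ on $\ab$, and let $r$ be the reflection in the wall.
\begin{enumerate}
\item There is an exact endofunctor $\Xi_r$ of $\Dc$ such that, for each of the two alcoves, $\Xi_r\nabla_\mu$ is an extension of $\nabla_\mu$ and $\nabla_{r\mu}$ in some order, and likewise for $\Delta_\mu$. If $\beta$ is simple and $n=0$, then $\Xi_r$ is the functor already defined.
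\item Every $\nabla_\mu^{\ab'}$ is positive for $\ab$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying moves for simple roots other than $\beta$, and then translating, we may assume that $\beta=\alpha$ is simple and $n=0$. Then $r=s$, and $J_s$ is a move from $\ab'$ to $\ab$. If $\pair\mu\alpha\geq0$, put $N=\nabla_\mu^\ab=\nabla_\mu^{\ab'}$. Then
\begin{equation}\label{eq:J}
\nabla^\ab_{s\mu}=J_sN,\qquad\nabla^{\ab'}_{s\mu}=J_s^{-1}N.
\end{equation}
The same formulae hold for the standard objects when $\pair\mu\alpha\leq0$. Now (1) follows by applying the triangles $J_s\to\Xi_s\to1$ and $1\to\Xi_s\to J_s^{-1}$ to $N$ and to $J_s^{\pm1}N$. Part (2) holds because $J_s^{-1}N$ is the cone of $N\to\Xi_sN$.
\end{proof}

When no alcove is specified, we mean $\ab_-$. Let $\sw$ be a reduced word for $w$ and let $\eta$ be dominant. Lemma \ref{lem:standard}(1) and \eqref{eq:J} give
\begin{equation}\label{eq:braid}
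\nabla_{w\eta}=J_\sw\Oc(\eta),\qquad\Delta_{-w\eta}=J_\sw\Oc(-\eta).
\end{equation}

\begin{proposition}\label{prop:good}
If $V$ is good, then $V\otimes\nabla_\nu$ is $\nabla$-filtered for every $\nu$.
\end{proposition}

\begin{proof}
We first show that $\RHom(\Delta_\mu^\ab,V\otimes\nabla_\nu^\ab)$ is connective, for any alcove $\ab$. Applying moves, we may assume that $\mu=0$ and that $\ab$ is in the dominant chamber, so that $\Delta^\ab_\mu=\Oc$. A general segment from $\ab_-$ to $\ab$ crosses every wall in the positive direction. By lemma \ref{lem:wall}(2), $\nabla^\ab_\nu$ is positive for $\ab_-$. It is therefore enough to show that each $\RHom(\Oc,V\otimes\nabla_{w\eta})$ is connective. Since $J_s\Oc\cong\Oc$, this follows from \eqref{eq:braid} and lemma \ref{lem:linebundles}(2). Letting $V$ run through good submodules of $\Oc(H)$, we see that $\RHom_Y(\Delta_\mu,\nabla_\nu)$ is also connective.

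Now let $\St=Y\times_ZY$. The strata given by the relative position of the two flags are smooth over $R$, of the expected dimension. So this fibre product is Tor-independent, Gorenstein and flat over $R$. Let $\sw$ and $\sw'$ be reduced words for $w$ and $w'$, and let $K\in D^b(\St)$ be the kernel of $J_\sw^{-1}J_{\sw'}$. Put $K^*=R\mathcal Hom(K,\Oc_\St)$. For dominant $\eta$, Grothendieck duality and \eqref{eq:braid} give
\begin{align*}
\RG(\St,K\otimes\Oc(\eta,\eta))&=\RHom_Y(\Delta_{-w\eta},\nabla_{w'\eta}),\\
\RG(\St,K^*\otimes\Oc(\eta,\eta))&=\RHom_Y(\Delta_{-w'\eta},\nabla_{w\eta}).
\end{align*}
Both are connective. Taking $\eta$ large, we find that $K$ and $K^*$ are connective. So $K$ is a maximal Cohen--Macaulay sheaf on $\St$, and in particular is flat over $R$.

For dominant $\eta$ and $\eta'$, the complex $\RHom(\Delta_{-w\eta},V\otimes\nabla_{w'\eta'})$ is the equivariant cohomology of the $R$-flat sheaf $V\otimes K\otimes\Oc(\eta,\eta')$. Its derived tensor product with a residue field of $R$ thus has no cohomology in negative degrees. As it is perfect and connective, it is a projective module in degree $0$.
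\end{proof}

\subsection{Tilting bundles}
Let $\Tc\subset\Dc$ be the full subcategory of objects that are both $\Delta$-filtered and $\nabla$-filtered. Let $\prec$ be the Bruhat order on $\XX$ relative to $\ab_-$. It is generated by the relations $r\mu\prec\mu$, for $r$ the reflection in a hyperplane separating $\mu$ from $\ab_-$. So if $\nu\prec\mu$, then $\nu$ is in the convex hull of $W\mu$, and $\nu$ is closer than $\mu$ to every $c\in\ab_-$. In particular, if $\lambda$ is antidominant and $\nu\prec\lambda$, then $|\nu|<|\lambda|$.

\begin{proposition}\label{prop:tilting}
\begin{enumerate}
\item For each $\mu$ there are $P_\mu\in\Tc$ and triangles $\Delta_\mu\to P_\mu\to N'$ and $N\to P_\mu\to\nabla_\mu$. Here $N'$ is $\Delta$-filtered and $N$ is $\nabla$-filtered, with factors indexed by weights $\nu\prec\mu$. If $\lambda\in W\mu$ is antidominant, we may take $P_\mu=\Xi_\sw P_\lambda$ for a suitable $\sw$.
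\item The objects of $\Tc$ are vector bundles. For $P,P'\in\Tc$, the complex $\RHom_Y(P,P')$ is a projective $\Oc(Z)$-module in degree $0$.
\item $\Tc$ is stable under $\Xi_s$, under $f^*$, and under tensoring with tilting modules. The action of $\Sc$ over $U$ extends to an action on $\Tc$, with $A_s$ acting as $\Xi_s$ and $f^*(A\otimes P)=f^*A\otimes f^*P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mu=r_1\cdots r_n\mu_0$, where $\mu_0$ is in the closure of $\ab_-$, the $r_i$ are reflections in walls of $\ab_-$, and $n$ is minimal. We may choose this expression to be a word in $W$ followed by an expression for $\lambda$. By lemma \ref{lem:standard}(1), $\Oc(\mu_0)$ is both standard and costandard. Put $P_\mu=\Xi_{r_1}\cdots\Xi_{r_n}\Oc(\mu_0)$. By lemma \ref{lem:wall}, its factors are indexed by the subwords, which gives (1).

For $P\in\Tc$ and dominant $\eta$, both $\RHom_Y(\Oc(-\eta),P)$ and $\RHom_Y(P,\Oc(\eta))$ are connective, by proposition \ref{prop:good}. So $P$ and $P^\vee$ are connective, and $P$ is a vector bundle. Likewise $\RHom_Y(P,P')$ and its $\Oc(Z)$-dual $\RHom_Y(P',P)$ are connective perfect complexes. This proves (2).

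Stability under $\Xi_s$ is lemma \ref{lem:wall}. The autoequivalence $f^*$ permutes the $\Oc(\mu)$ through an isometry preserving $\ab_-$, so it permutes the $\Delta_\mu$ and the $\nabla_\mu$. For a tilting module $V$, apply proposition \ref{prop:good} to $V$ and $V^\vee$. The last statement holds because restriction of vector bundles from $Y$ to $Y_U$ is fully faithful.
\end{proof}

By (1) and induction, a $\nabla$-filtered object has a finite left resolution by summands of sums of the $P_\nu$, with $\nabla$-filtered syzygies. Each $\nu$ that occurs is $\preceq$ the index of a factor of the object. Dually, $\Delta$-filtered objects have right resolutions. For an object of $\Tc$ these resolutions split.

\section{Exactness -- proofs}\label{sec:exact}

For a good module $V$ and $A\in\Sc$, define a $\Tc$-bimodule and its coend by
\[\Phi(P,P')=\Hom(P,V\otimes A\otimes f^*P'),\qquad\Nc_V(A)=\int^{P\in\Tc}\Phi(P,P).\]
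A morphism $(C,u):A\to A'$ in $\Pc$ sends $b:P\to VAf^*P$ to
\begin{equation}\label{eq:action}
u\circ(C\otimes b):CP\to VCAf^*P\to VA'f^*(CP).
\end{equation}
This makes $\Nc_V$ a $\Pc$-module. We will show that it is projective.

\subsection{The filtration}
Choose a total order on the antidominant weights which refines the order by norm. For antidominant $\lambda$, let $\Dc_{\leq\lambda}$ be the thick subcategory generated by the $\Oc(\mu)$ with $\mu$ in the orbit of $\lambda$ or of an earlier weight. Define $\Dc_{<\lambda}$ similarly, and put $\Dc_\lambda=\Dc_{\leq\lambda}/\Dc_{<\lambda}$. By lemma \ref{lem:rankone}, these categories are stable under $\Xi_s$ and $J_s^{\pm1}$.

Let $J$ be $J_\sw$ for a reduced word of the longest element $w_0$. It is a composite of moves from $\ab_+$ to $\ab_-$. For $\mu\in W\lambda$, lemma \ref{lem:rankone}(1) and \eqref{eq:J} show that $\nabla_\mu\cong\Oc(\mu)\cong\Delta_\mu^{\ab_+}$ in $\Dc_\lambda$. Hence
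\begin{equation}\label{eq:ringel}
J\nabla_\mu\cong\Delta_{w_0\mu}\quad\text{in }\Dc_\lambda.
\end{equation}
In particular $\Dc_{\leq\lambda}$ is generated by the $\nabla_\mu$ that it contains, and also by the $\Delta_\mu$. The remaining $\nabla_\mu$ are right orthogonal to it. So each $N\in\Dc$ has a functorial map $N_{\leq\lambda}\to N$, with $N_{\leq\lambda}\in\Dc_{\leq\lambda}$ and with cone right orthogonal to $\Dc_{\leq\lambda}$. This construction commutes with $\Xi_s$ and $J_s$, and preserves $\nabla$-filtered objects.

Put $\Tc_{\leq\lambda}=\Tc\cap\Dc_{\leq\lambda}$, and define $\Tc_{<\lambda}$ similarly. Let $\Tc_\lambda$ be the quotient of $\Tc_{\leq\lambda}$ by the maps that factor through $\Tc_{<\lambda}$. These are Krull--Schmidt categories with an action of $\Sc$. By proposition \ref{prop:tilting}, every object of $\Tc_\lambda$ is a summand of some $CP_\lambda$ with $C\in\Sc$. Taking coends over $\Tc_{\leq\lambda}$ and $\Tc_{<\lambda}$ gives $\Pc$-modules $\Nc_V^{\leq\lambda}$ and $\Nc_V^{<\lambda}$, whose colimit over $\lambda$ is $\Nc_V$.

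\begin{lemma}\label{lem:injective}
The map $\Nc_V^{<\lambda}\to\Nc_V^{\leq\lambda}$ is injective.
\end{lemma}

\begin{proof}
We may evaluate at $A=A_\sw$. The functor $\Psi=V\otimes\Xi_\sw f^*$ is then defined on $\Dc$ and preserves $\nabla$-filtered objects.

Let $N'$ be $\Delta$-filtered and $N$ be $\nabla$-filtered. Then $\Hom(N',\Psi N)$ has two actions of $R$, one through each argument. The triangles in the proof of lemma \ref{lem:wall} are triangles of functors, and $J_s$ is semilinear. So this bimodule has a finite filtration whose quotients are projective $R$-modules, on each of which the two actions differ by some $\gamma\in Wf$. Let $\mu_1,\dots,\mu_n$ be a basis of $\XX$. The fixed scheme of $\gamma$ on $T$ is finite over $\Oc$, so the elements $e^{\mu_i}-\gamma^*e^{\mu_i}$ form a regular sequence in $R$. Thus the Koszul complex of $\Hom(N',\Psi N)$, for the differences of the two actions of the $e^{\mu_i}$, has homology only in degree $0$. By continuity, this homology is the largest quotient on which the two actions of $R$ agree. We denote such quotients by a bar.

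Then $\bar\Phi$ is a bimodule for the $R$-linear category $\Tc$, and has the same coends as $\Phi$. Consider the ideal $\Ic_{\leq\lambda}(P,P')=\Hom(P,P'_{\leq\lambda})$ of $\Hom(P,P')$. Resolving $P'_{\leq\lambda}$ by objects of $\Tc_{\leq\lambda}$ shows that
\[\Ic_{\leq\lambda}(P,P')=\int^{P''\in\Tc_{\leq\lambda}}\Hom(P,P'')\otimes_R\Hom(P'',P').\]
Hence $\Nc_V^{\leq\lambda}(A)$ is the tensor product of $\Ic_{\leq\lambda}$ and $\bar\Phi$ over $\Tc^{\mathrm{op}}\otimes_R\Tc$, and similarly for $<\lambda$.

The quotient $\Ic_{\leq\lambda}/\Ic_{<\lambda}$ is filtered by the bimodules $\Hom(P,\nabla_\mu)\otimes_R\Hom(\Delta_\mu,P')$, for $\mu\in W\lambda$. It suffices to show that these have no higher Tor with $\bar\Phi$. Choose resolutions $\Delta_\mu\to P^\bullet$ and $P_\bullet\to\nabla_\mu$ by objects of $\Tc$. They give a projective resolution of the bimodule, so the Tor groups are the homology of $\bar\Phi(P^\bullet,P_\bullet)$. The only homology of the bounded complex $\Phi(P^\bullet,P_\bullet)$ is $\Hom(\Delta_\mu,\Psi\nabla_\mu)$, in degree $0$. This homology, and every term of the complex, is acyclic for the Koszul complex. So $\bar\Phi(P^\bullet,P_\bullet)$ also has homology only in degree $0$.
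\end{proof}

\subsection{The graded pieces}
Fix $\lambda$, and let $I$ be the set of simple roots orthogonal to it, so that its stabiliser is $W_I$. Let $\Sc_I$ be the category of $(R,R^I)$-bimodules that are summands of restrictions of objects of $\Sc$. In the next two proofs, $C$ and $C'$ denote sums of bimodules $A_\sw$. They act on all of $\Dc$ through the functors $\Xi_\sw$.

\begin{lemma}\label{lem:stratum}
There is an $\Sc$-linear equivalence $\Tc_\lambda\cong\Sc_I$ taking $P_\lambda$ to $R$. The functor $\Tc_\lambda\to\Dc_\lambda$ is fully faithful.
\end{lemma}

\begin{proof}
The cone of $C\Delta_\lambda\to CP_\lambda$ is $\Delta$-filtered and lies in $\Dc_{<\lambda}$. So the map
\[\Hom(CP_\lambda,C'P_\lambda)\to\Hom(C\Delta_\lambda,C'P_\lambda)\]
is surjective. Resolving the cone, we see that its kernel consists of the maps that factor through $\Tc_{<\lambda}$. Since $C\Delta_\lambda$ is left orthogonal to $\Dc_{<\lambda}$, the target is the space of morphisms in $\Dc_\lambda$. This proves the second statement. By adjunction and $\Delta_\lambda=\Oc(\lambda)$, the target is a space of maps between vector bundles, and so it can be computed on $Y_U$.

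Over the regular semisimple locus, an equivariant bundle on $Y$ is graded by the characters of the stabiliser $T$. The action of $\Sc$ replaces these \emph{generic weights} by $W$-conjugates. For $P\in\Tc_{\leq\lambda}$, let $P^{(\lambda)}$ be the largest subsheaf of $P|_{Y_U}$ whose generic weights lie in $W\lambda$. This construction is functorial, commutes with $\Sc$ and kills $\Tc_{<\lambda}$. By \eqref{eq:braid}, each $\Delta_\nu|_{Y_U}$ is a line bundle with generic weight in $W\nu$. Hence $P_\lambda^{(\lambda)}=\Oc(\lambda)$, and every map $C\Oc(\lambda)\to C'P_\lambda$ over $U$ lands in $C'\Oc(\lambda)$. So $P\mapsto P^{(\lambda)}$ is fully faithful on $\Tc_\lambda$.

The bundle $\Oc(\lambda)$ descends to a line bundle $\Lc$ on $Y_{I,U}$, and $C\Oc(\lambda)=C\otimes_{R^I}\Lc$ over $U$. As a bundle on $U$, $\Lc$ has the generic weights $W\lambda$, each with multiplicity one. An equivariant $\Oc_U$-linear endomorphism of $\Lc$ therefore commutes with $R^I$, and so lies in $\Oc(Y_{I,U})^H=R^I$. Since $C'$ is projective over $R^I$, it follows that
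\[\Hom(C\otimes_{R^I}\Lc,C'\otimes_{R^I}\Lc)=\Hom_{(R,R^I)}(C,C').\qedhere\]
\end{proof}

\begin{lemma}\label{lem:projective}
The $\Pc$-module $\Nc_V^{\leq\lambda}/\Nc_V^{<\lambda}$ is projective.
\end{lemma}

\begin{proof}
Let $\Phi^\lambda$ be the quotient of the restriction of $\Phi$ to $\Tc_{\leq\lambda}$ by the sub-bimodule generated by the $\Phi(P,P')$ with $P$ or $P'$ in $\Tc_{<\lambda}$. It is a bimodule for $\Tc_\lambda=\Sc_I$, and the module in question is $\int^{Q\in\Sc_I}\Phi^\lambda(Q,Q)$.

\emph{Step 1: the module is a summand of $\Nc'=\int^{C\in\Sc}\Phi^\lambda(CP_\lambda,CP_\lambda)$.} Restriction from $\Sc$ to $\Sc_I$ gives a map from $\Nc'$ to it. For $Q\in\Sc_I$ we have $Q\otimes_{R^I}R\in\Sc$, by section \ref{sec:soergel}. Consider the maps of $(R,R^I)$-bimodules
\[i:Q\to Q\otimes_{R^I}R,\qquad j=1\otimes\partial_I:Q\otimes_{R^I}R\to Q.\]
They are natural in $Q$, they commute with tensoring on the left by $\Sc$, and $ji=1$. So $b\mapsto i\circ b\circ j$ defines a map of coends in the other direction, which commutes with the action \eqref{eq:action}. It is a section, because $ibj$ and $bji=b$ have the same class in the coend over $\Sc_I$.

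\emph{Step 2: computation of $\Phi^\lambda$.} Let $A$ be a sum of bimodules $A_\sw$, and put $C''=A\otimes f^*C'$ and $N=V\otimes f^*\nabla_\lambda$. The maps $\Delta_\lambda\to P_\lambda\to\nabla_\lambda$ induce a map
\[\Phi(CP_\lambda,C'P_\lambda)\to\Hom(C\Delta_\lambda,C''N).\]
The cone of $C\Delta_\lambda\to CP_\lambda$ is $\Delta$-filtered, the fibre of $C'P_\lambda\to C'\nabla_\lambda$ is $\nabla$-filtered, and both lie in $\Dc_{<\lambda}$. As in lemma \ref{lem:stratum}, it follows that the map is surjective and identifies its target with $\Phi^\lambda(CP_\lambda,C'P_\lambda)$. Writing $\bar N$ for the image of $N_{\leq\lambda}$ in $\Dc_\lambda$, we obtain
\begin{equation}\label{eq:Phi}
\Phi^\lambda(CP_\lambda,C'P_\lambda)=\Hom_{\Dc_\lambda}(CP_\lambda,C''\bar N).
\end{equation}

We have $f^*\nabla_\lambda=\nabla_{\lambda'}$ for an antidominant $\lambda'$. By \eqref{eq:braid}, $N=JN'$ with $N'=V\otimes\Oc(w_0\lambda')$. Both $N$ and $N'$ are $\nabla$-filtered, by proposition \ref{prop:good}. By \eqref{eq:ringel}, $\bar N$ is therefore filtered both by standard and by costandard objects of $\Dc_\lambda$. Choose a map $P\to N_{\leq\lambda}$ with $P\in\Tc_{\leq\lambda}$ and with $\nabla$-filtered fibre. It splits in $\Dc_\lambda$, because $\bar N$ has a standard filtration. So $\bar N$ is a summand of $P$ in $\Dc_\lambda$. By lemma \ref{lem:stratum}, it corresponds to an object $Q\in\Sc_I$.

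The map $P\to N$ lifts to a map of vector bundles $P\to V\otimes f^*P_\lambda$, since $V\otimes f^*P_\lambda\to N$ has $\nabla$-filtered fibre. Composition with this lift gives a map
\[\Hom_{(R,R^I)}(C,A\otimes f^*C'\otimes Q)\to\Phi^\lambda(CP_\lambda,C'P_\lambda).\]
By construction it is natural in $A,C,C'\in\Sc$ and compatible with tensoring on the left by $\Sc$. It is an isomorphism by \eqref{eq:Phi}.

\emph{Step 3.} Put $Q'=Q\otimes_{R^I}R\in\Sc$. The pairing given by $\partial_I$ is perfect, so $-\otimes_{R^I}R$ is right adjoint to restriction. Therefore
\[\Nc'(A)=\int^C\Hom_\Sc(C,A\otimes f^*C\otimes Q')=\int^C\Hom_\Sc(C\otimes Q'^\vee,A\otimes f^*C).\]
This is the representable module $\Hom_\Pc(Q'^\vee,A)$.
\end{proof}

Lemmas \ref{lem:injective} and \ref{lem:projective} show that $\Nc_V$ is projective.

\subsection{The functor}
The group $H$ acts on each $\Hom_Y(P,P')$. For $A\in\Sc$, we view the elements of
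\[\bigoplus_{P\in\Tc}\Oc(H)\otimes\Hom_Y(P,A\otimes f^*P)\]
as functions of $g\in H$. Let $\Mc(A)$ be the quotient by the relations
\[b(g)\circ z=\bigl(A\otimes f^*(g\cdot z)\bigr)\circ b(g),\]
for $z\in\Hom_Y(P,P')$ and $b\in\Oc(H)\otimes\Hom_Y(P',A\otimes f^*P)$. This is a module over $\Oc(Z\times H)$. Taking $z\in\Oc(Z)$ shows that it is killed by the equations $h=g^{-1}f(h)g$. These equations cut out $X$ in $Z\times H$, because $X\to T/W$ factors through a finite $\Oc$-scheme supported on the image of $\Omega$. Formula \eqref{eq:action} makes $\Mc$ a functor from $\Pc$ to $\Oc(X)$-modules.

Since $Y$ is projective over the affine scheme $Z$, finitely many of the $\Oc(\mu)$ generate its derived category. So some $P_0\in\Tc$ is a tilting generator on $Y$. By proposition \ref{prop:tilting}(2), every object of $\Tc$ is a summand of a power of $P_0$ once we forget equivariance. Put $\Ac=\End_Y(P_0)$, and use a subscript $X$ for base change from $Z$ to $X$. Then
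\begin{equation}\label{eq:HH}
\Mc(A)=HH_0\bigl(\Ac_X/\Oc(X),\ \Hom_Y(P_0,A\otimes f^*P_0)_X\bigr),
\end{equation}
where $z\in\Ac$ acts on the target through $f^*(g\cdot z)$. In particular $\Mc(A)$ is finite over $\Oc(X)$.

\begin{proposition}\label{prop:flat}
The $\Pc$-module $\Mc$ is a filtered colimit of projective modules. For a twisting character $\chi$ we have $\Mc(\chi_*A)\cong\chi_*\Mc(A)$, naturally in $A\in\Pc$.
\end{proposition}

\begin{proof}
Translation by $\chi$ commutes with $H$, $W$ and $f$, and fixes each $\Oc(\mu)$. This gives the second statement.

The colimit of the $\Nc_V$, over good $V\subset\Oc(H)$, is
\[\Nc(A)=\int^{P\in\Tc}\Hom_Y(P,A\otimes f^*P),\]
where only equivariant morphisms are used to form the coend. The inclusion of the constant functions gives a map of $\Pc$-modules $\Nc\to\Mc$. We show that it is an isomorphism.

For $P,P'\in\Tc$ and good $V$, consider the composition map
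\[\int^{P''\in\Tc}\Hom(P,V\otimes P'')\otimes\Hom_Y(P'',P')\to V\otimes\Hom_Y(P,P').\]
If $V$ is tilting then $V^\vee\otimes P\in\Tc$, and the map is an isomorphism by Yoneda's lemma. By proposition \ref{prop:good}, both sides are right exact on short exact sequences of good modules. So it is an isomorphism for all good $V$, and then for $V=\Oc(H)$. That is, the map
\[\int^{P''\in\Tc}\Hom_Y(P,P'')\otimes\Hom_Y(P'',P')\to\Oc(H)\otimes\Hom_Y(P,P')\]
sending $u\otimes v$ to $g\mapsto v\circ(g^{-1}\cdot u)$ is an isomorphism. Now tensor both sides with the bimodule $\Hom_Y(P',A\otimes f^*P)$, over the category with the objects of $\Tc$ and the morphisms $\Hom_Y$. The left side becomes $\Nc(A)$, the right side becomes $\Mc(A)$, and the induced map is the one above.
\end{proof}

\section{Cycles of types -- proofs}\label{sec:cycles}

For a word $\sw=(s_1,\dots,s_n)$, form the derived fibre products
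\[S_\sw=Y^\circ\times_{Y^\circ_{s_1}}Y^\circ\times\dots\times_{Y^\circ_{s_n}}Y^\circ,\qquad X_\sw=S_\sw\times_{Y^\circ\times Y^\circ}(Y^\circ\times H).\]
In the second of these we use the two outer projections of $S_\sw$ and the map
\[\gamma:Y^\circ\times H\to Y^\circ\times Y^\circ,\qquad\gamma(y,g)=(g^{-1}f(y),y).\]
The natural map $X_\sw\to H\times H$ is proper and factors through $X$.

\begin{proposition}\label{prop:MCM}
We have $\Mc(A_\sw)=\RG(X_\sw,\Oc)$, and this is a maximal Cohen--Macaulay $\Oc(X)$-module. The action of $R$ on it comes from the image of $y$ in $T$.
\end{proposition}

\begin{proof}
Let $Y_X$ be the derived fibre product $Y\times_ZX$, and let $\phi$ be its endomorphism $y\mapsto g^{-1}f(y)$. The generator $P_0$ identifies the derived category of $Y_X$ with that of $\Ac_X$. Under this equivalence, the bimodule in \eqref{eq:HH} corresponds to the functor $\Xi_\sw\phi^*$. So its Hochschild complex over $\Oc(X)$ is the trace of that functor, which is the cohomology of the restriction of its kernel to the diagonal \cite{BFN}. The kernel of $\Xi_\sw$ is the direct image of the structure sheaf of $S_\sw$. So this trace is $\RG(X_\sw,\Oc)$, with $R$ acting as stated. Thus $\RG(X_\sw,\Oc)$ is connective, and its $H^0$ is $\Mc(A_\sw)$.

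The derived scheme $X_\sw$ is an iterated fibre product of smooth schemes with trivial canonical bundles, and has virtual relative dimension $d$. By Grothendieck duality, the perfect complex $\RG(X_\sw,\Oc)$ on $H\times H$ is dual to its own shift by $-d$. Being connective, it is locally a complex of vector bundles in degrees $[-d,0]$. Its support has codimension at least $d$. By the acyclicity lemma, it is a Cohen--Macaulay module of codimension $d$, in degree $0$.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
The generalised $t$-eigenspace of $R$ on $\Mc(A_\sw)_E$ has cycle $\sum_wn_w(\sw)\,\Cc(w,t)$, where the sum is over those $w$ with $f(t)=wt$.
\end{proposition}

\begin{proof}
We work over $\CC$. The irreducible components of $Y^\circ\times_HY^\circ$ are the closures $\St_w$ of the graphs $\{(wy,y)\}$ over the regular semisimple locus. The kernel of $\Xi_\sw$ has generic multiplicity $n_w(\sw)$ along $\St_w$. By proposition \ref{prop:MCM} and the Riemann--Roch theorem \cite[\S18.3]{Ful}, the cycle of $\Mc(A_\sw)$ is the direct image on $X$ of $\sum_wn_w(\sw)\,\gamma^![\St_w]$. This identity respects the decomposition according to the image $t$ of $y$ in $T$, and on $\gamma^{-1}(\St_w)$ we have $f(t)=wt$. So we must show that the $t$-part of $\gamma^![\St_w]$ has multiplicity $m((w,t),\cf)$ along each component $\cf$.

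Take $x=(h,g)$ in the stratum dense in $\cf$. Write $h=h_s\exp(e)$, where $h_s$ is semisimple and $e$ is nilpotent. Complete $e$ to an $\mathfrak{sl}_2$-triple in the centraliser of $h_s$, with lowering element $e'$ and cocharacter $\xi$. The automorphism $a=\Ad(g^{-1})\circ\delta$ satisfies $a(h_s)^q=h_s$ and $a(e)=q^{-1}e$. We may multiply $g$ by any element of the identity component of the centraliser of $h$. Using its unipotent radical, we arrange that $a=a_0\circ\Ad\xi(q^{-1/2})$ with $a_0$ fixing the triple. Using its reductive part, we arrange that $a_0$ has finite order. This is possible because every component of a linear algebraic group contains an element of finite order.

Let $\Sigma$ be a small ball about $h$ in the slice $h_s\exp(e+\ker\operatorname{ad}e')$, where the kernel is taken in the Lie algebra of the centraliser of $h_s$. This slice is transverse to the conjugacy class of $h$. The map $h'\mapsto g^{-1}f(h')g=a(h')^q$ acts linearly on it, and all its eigenvalues have absolute value at least $q$. Let $\Sigma'\subset H$ be a slice through $1$ transverse to the centraliser of $h$. Conjugation identifies $\Sigma'\times\Sigma$ with a neighbourhood of $h$. Since $1$ is not an eigenvalue on $\Sigma$, the equations of $X$ have invertible derivative on $\Sigma\times g\Sigma'$. So $X$ is smooth at $x$, and $\Sigma\times g\Sigma'$ meets it transversally there. We compute the multiplicity on this transversal.

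The preimage $Y_\Sigma$ of $\Sigma$ in $Y^\circ$ is a manifold that retracts onto $\Bc_h$. Near $\Bc_h$ we have $Y^\circ=\Sigma'\times Y_\Sigma$, and $\St_w$ is the product of the diagonal of $\Sigma'$ with its restriction to $\Sigma$. The multiplicity is therefore the $t$-part of the intersection number, in $Y_\Sigma\times Y_\Sigma$, of $\St_w$ with the graph of $\phi(y)=g^{-1}f(y)$. For a suitable ball $\Sigma$, the inverse of $\phi$ maps $Y_\Sigma$ into a compact subset of itself. The correspondence $\St_w$ is proper over both factors, and it acts on $H^*(Y_\Sigma)=H^*(\Bc_h)$ by the Springer action \cite[Chapter 3]{CG}. By the Lefschetz formula, the intersection number is the alternating trace of $(\phi^*\circ w)^{-1}$ on $H^*(\Bc_{h,t})$.

The operator $\phi^*$ normalises the action of $W$, and a power of it is induced by an element of the centraliser of $h$. So $\phi^*\circ w$ has finite order. As it preserves rational cohomology, it has the same trace as its inverse. The multiplicity is therefore $m((w,t),x)$.
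\end{proof}

\end{document}
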